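\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\bw{{\mathbf w}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mesh}{mesh}

\begin{document}

\title[Realizing $\Z^d$-actions on surfaces]{Realizing measure preserving $\Z^d$-actions by homeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every free probability measure preserving action of $\Z^d$, $d\geq 2$, is isomorphic to an action by area-preserving homeomorphisms of any prescribed closed surface. If the action is ergodic and the surface is the torus or the Klein bottle, then the model can be chosen minimal and uniquely ergodic. In particular, two commuting homeomorphisms of the two-torus can generate a minimal $\Z^2$-action of any topological entropy.
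\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A classical problem of ergodic theory asks which abstract measure preserving systems can be realized on a manifold. Lind and Thouvenot \cite{LT} proved that every aperiodic ergodic transformation of finite entropy is isomorphic to a homeomorphism of the two-torus preserving Lebesgue measure. They realized the transformation by a fully supported invariant measure of a hyperbolic toral automorphism, and then applied a theorem of Oxtoby and Ulam \cite{OU}. After further work by Quas and Soo \cite{QS}, the restriction on entropy was removed by Chandgotia and Meyerovitch \cite{CM}, who showed that a single homeomorphism carries fully supported copies of all aperiodic transformations. The realization problem for more general actions is raised in item (6) of their closing list of questions.

We study this problem for several commuting transformations, that is, for actions of $\Z^d$ with $d\geq 2$, and we keep the original setting of surfaces. The main embedding theorem of \cite{CM} does apply to $\Z^d$-actions, but it needs a target with a form of specification. For $d=1$ such targets come from hyperbolicity or from generic perturbations, and neither source is available here. The centralizer of a hyperbolic automorphism of the two-torus is virtually cyclic, and perturbing one generator destroys commutativity. Moreover, a smooth $\Z^d$-action has zero entropy, and Katok and Thouvenot \cite{KT} found finer obstructions to smooth realization. We know of no earlier example of a $\Z^2$-action on a surface with positive topological entropy.

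We show that for homeomorphisms there is no obstruction at all. We say that an action by homeomorphisms {\em models} a measure preserving system if it has an invariant probability measure of full support for which it is isomorphic to that system.

\medskip
{\bf Theorem\,\ref{thm:universal}.} Every closed connected surface admits a $\Z^d$-action which models every free probability measure preserving $\Z^d$-action.
\medskip

Consequently every free system, for example a Bernoulli shift over $\Z^2$, is isomorphic to an area-preserving action on the torus, on the sphere, or on any other closed surface, see Corollary~\ref{cor:area}.

One can also ask for a model with no other invariant measure. On the Cantor set, every free ergodic system has a minimal and uniquely ergodic model. This is due to Jewett \cite{Jew} and Krieger \cite{Kri} for $d=1$, and to Weiss \cite{Wei} for $d\geq 2$. On the two-torus, Rees \cite{Rees} constructed a minimal homeomorphism of positive entropy. B\'eguin, Crovisier and Le Roux \cite{BCL1,BCL2} developed her technique and obtained minimal and uniquely ergodic models for all ergodic transformations with an irrational eigenvalue. We prove such a theorem in higher rank, with no assumption on the spectrum.

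\medskip
{\bf Theorem\,\ref{thm:strict}.} Every free ergodic probability measure preserving $\Z^d$-action, $d\geq 2$, is modeled by a minimal and uniquely ergodic action on the torus, and by one on the Klein bottle.
\medskip

This fails on every other closed surface, see Remark~\ref{rem:sharp}.

Our actions are limits of actions contained in flows, in the spirit of the method of Anosov and Katok \cite{AK}, so the generators commute at every step. To make an orbit follow a prescribed pattern, we have to push its points along arcs by amounts which depend on $d$ parameters. On a surface such arcs tend to cross, and pushes along crossing arcs do not commute. We therefore perform all pushes along one periodic orbit of the flow, by folding that orbit inside a thin annulus as in Handel's construction \cite{Han}. A pattern is then just a real function on $\Z^d$, and the minimum of two allowed patterns is again allowed. This lets us cut patterns off and deform them to zero.

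As in \cite{Rees,BCL1}, different patterns are carried by orbits which come very close together at the boundary of a tower. (For a single homeomorphism, positive entropy was combined with Handel's construction in a different way by Boro\'nski, Clark and Oprocha \cite{BCO}.) The isomorphism is a limit of approximate embeddings built from Rokhlin towers, as in \cite{CM}. For unique ergodicity we also use an idea of Fathi and Herman \cite{FH}.

The paper is organized as follows. Section~\ref{sec:prel} contains notation and the classical results we need. In Section~\ref{sec:flows} we show how to fold a periodic orbit. In Section~\ref{sec:templates} we introduce templates, which are the approximating actions together with the jumps that later approximations are allowed to make. Section~\ref{sec:step} contains the inductive step, which is the core of the argument. In Section~\ref{sec:main} we pass to the limit and prove both theorems.

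\section{Preliminaries}\label{sec:prel}

Throughout, $d\geq 2$, and $M$ is a closed connected surface with metric $\dist$ and Euler characteristic $\chi(M)$. On $M\times M$ we use the maximum metric. We write $N_\eps(R)$ for the closed $\eps$-neighborhood of a set $R$, and $\Gamma(h)$ for the graph of a map $h$. An {\em action} is a homomorphism $a\mapsto\rho^a$ from $\Z^d$ to the group of homeomorphisms of $M$.

The standard basis of $\Z^d$ is $e_1,\ldots,e_d$, and $|\cdot|$ denotes the maximum norm of a vector or the cardinality of a finite set. A {\em box} is a product of $d$ finite intervals of integers. Its {\em boundary} $\partial B$ consists of those $a\in B$ for which some $a\pm e_i$ lies outside $B$.

A {\em system} $(Y,\nu,T)$ is a measure preserving Borel action of $\Z^d$ on a standard probability space. It is {\em free} if $T^ay\neq y$ for all $a\neq 0$ and almost all $y$. We use the following two theorems.

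\begin{theorem}[Rokhlin lemma, \cite{Con,KW}]\label{thm:rokhlin}
If $(Y,\nu,T)$ is free, $B$ is a box, and $\eps>0$, then there is a Borel set $E\subset Y$ such that the sets $T^aE$, $a\in B$, are disjoint and their union has measure greater than $1-\eps$.
\end{theorem}

\begin{theorem}[Oxtoby and Ulam \cite{OU}, see also \cite{Fat}]\label{thm:OU}
If $\mu$ and $\mu'$ are non-atomic Borel probability measures of full support on $M$, then $h_*\mu=\mu'$ for some homeomorphism $h$ of $M$.
\end{theorem}

\begin{lemma}\label{lem:ergodic}
Let $(Y,\nu,T)$ be ergodic and let $g\colon Y\to\R$ be bounded and measurable. As all sides of a box $Q$ tend to infinity,
$$\max_{b\in Q}\Big|\frac1{|Q|}\sum_{a\in Q}g(T^{a-b}y)-\int g\,d\nu\Big|\to 0\quad\text{in measure.}$$
\end{lemma}
\begin{proof}
Assume $\int g\,d\nu=0$. By the mean ergodic theorem, the ergodic average $g_1$ of $g$ over a fixed large cube has $\|g_1\|_1$ as small as we like. Replacing $g$ by $g_1$ changes the maximum by an amount which tends to $0$ uniformly. For $g_1$, the maximum is at most $2^d$ times the average of $|g_1(T^ay)|$ over $a\in Q-Q$, so its integral is at most $2^d\|g_1\|_1$.
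\end{proof}

For $x,x'\in\R$ let $\langle x,x'\rangle$ be the closed interval with endpoints $x$ and $x'$. For a compact interval $P\subset\R$, possibly a point, let $r_P\colon\R\to P$ be the nearest point retraction.

\begin{lemma}\label{lem:min}
The following hold.
\begin{itemize}
\item[(i)] A composition $r_P\circ r_{P'}$ is again of the form $r_{P''}$.
\item[(ii)] If $r_P(x)\neq r_P(x')$, then both numbers lie in $\langle x,x'\rangle$.
\item[(iii)] The interval $\langle\min\{x,y\},\min\{x',y'\}\rangle$ is contained in $\langle x,x'\rangle$ or in $\langle y,y'\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
The composition in (i) is $r_{P\cap P'}$ if the intervals meet, and is constant otherwise. In (ii), if $x<x'$, then $x<\max P$ and $x'>\min P$, so $x\leq r_P(x)<r_P(x')\leq x'$. In (iii) we may assume that $x$ is the smallest of the four numbers, and then the interval lies in $[x,x']$.
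\end{proof}

\section{Flows with a marked orbit}\label{sec:flows}

\begin{definition}
A {\em marked flow} of period $\ell>0$ is a pair $(\phi,\Phi)$, where $\phi$ is a continuous flow on $M$ and $\Phi\colon\R\to M$, for which there is an embedding $j\colon(\R/\ell\Z)\times[-1,1]\to M$ such that
$$\phi^t(j(u,y))=j(u+t,y)\quad\text{and}\quad\Phi(u)=j(u,0)$$
for all $t,u,y$. We call $\Phi(\R)$ the {\em marked orbit}.
\end{definition}

If $h$ is a homeomorphism of $M$, then the {\em conjugate} $(h\phi h^{-1},h\circ\Phi)$ is a marked flow of the same period. The next lemma folds the marked orbit along itself, while keeping control of all other orbits.

\begin{lemma}\label{lem:fold}
Let $(\phi,\Phi)$ be a marked flow of period $\ell$, let $c\colon\R\to\R$ be continuous and $\ell$-periodic, and let $\eps>0$. Then there is a conjugate $(\phi',\Phi')$ with the following properties.
\begin{itemize}
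\item[(i)] $\dist(\Phi'(t),\Phi(t+c(t)))<\eps$ for all $t$.
\item[(ii)] For every $x\in M$, either $\phi'^t(x)=\phi^t(x)$ for all $t$, or there are $u\in\R$ and a compact interval $P$ such that, for all $t$,
$$\dist\big(\phi'^t(x),\Phi(u+t+r_P(c(u+t)))\big)<\eps.$$
\end{itemize}
\end{lemma}
\begin{proof}
Take $H>\max|c|$. For $v\in[-H,H]$ let
$$P(v)=[2v-H,2v+H]\cap[-H,H].$$
Both endpoints of $P(v)$ are continuous and non-decreasing in $v$, and $P(\pm H)=\{\pm H\}$. Hence, for $0<\tau<1$, the maps
$$k_u(v)=(1-\tau)\,r_{P(v)}(c(u))+\tau v$$
are increasing homeomorphisms of $[-H,H]$ which depend continuously on $u\in\R/\ell\Z$. Note that $|k_u(v)-r_{P(v)}(c(u))|\leq 2H\tau$.

On the $\phi$-invariant annulus $A=j((\R/\ell\Z)\times[-\tau,\tau])$ we use the slanted coordinates $\iota(u,v)=j(u+v,\tau v/H)$, where $|v|\leq H$. Then $\phi^t(\iota(u,v))=\iota(u+t,v)$. Define $h(\iota(u,v))=\iota(u,k_u(v))$, and let $h$ be the identity outside $A$. This is a homeomorphism of $M$. Let $(\phi',\Phi')$ be the conjugate by $h$.

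The two flows agree outside $A$. Every $x\in A$ has the form $h(\iota(u,v))$, and then
$$\phi'^t(x)=j\big(u+t+k_{u+t}(v),\,\tau k_{u+t}(v)/H\big).$$
For small $\tau$, uniform continuity of $j$ gives (ii) with $P=P(v)$. The case $u=v=0$ gives (i), since $P(0)=[-H,H]$.
\end{proof}

We now fix a non-empty class $\cF$ of marked flows on $M$ which is closed under conjugation.

Assume first that $\chi(M)\geq 0$. Then $M$ has a {\em standard} effective action of $\R/\Z$. On the sphere and the projective plane it is the rotation about an axis. On the torus $\R^2/\Z^2$, and on the Klein bottle, which is the quotient of $\R^2$ by the maps $(x,y)\mapsto(x,y+1)$ and $(x,y)\mapsto(x+\frac12,-y)$, it is the translation in $x$. Every orbit of least period $1$ can be marked. We let $\cF$ consist of all conjugates of these marked flows.

Assume next that $\chi(M)<0$, so that $M$ is the connected sum of $\T^2$ and a closed surface $\Sigma$. We use toral flows with one stop point, as in \cite{Oxt}. Fix $o\in\T^2$, polar coordinates $(r,\vartheta)$ near $o$, and a smooth function $\psi\geq 0$ on $\T^2$ which vanishes only at $o$ and equals $r^2$ near $o$. Replacing $o$ by the circle $\{r=0\}$, we get a torus with one hole. Gluing arcs of this circle like the sides of a polygon representing $\Sigma$, we get $M$. Thus $\T^2\setminus\{o\}$ is a dense open subset of $M$.

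Let $V$ be a smooth vector field on $\T^2$, with radial and angular components $V_1,V_2$ near $o$. There $\psi V=r^2V_1\partial_r+rV_2\partial_\vartheta$, so $\psi V$ extends smoothly to the circle $\{r=0\}$ and vanishes on it. Hence $\psi V$ generates a flow $\phi_V$ on $M$. By Gronwall's inequality, if $V'\to V$ uniformly, then $\phi_{V'}\to\phi_V$ uniformly on bounded time intervals. We call $V$ {\em fibered} if $V=v\,\partial_x$, with $v>0$, in some smooth coordinates $(x,y)\in\R^2/\Z^2$ on the torus. We let $\cF$ consist of all conjugates of marked flows $(\phi_V,\Phi)$ with $V$ fibered.

If $V$ is fibered, then any circle $\{y=y_0\}$ which misses $o$ can be marked after an arbitrarily small change of $V$. Indeed, the period $\ell(y)$ is smooth near $y_0$. Multiply $V$ by a smooth function of $y$ which is uniformly close to $1$ and equals $\ell(y)/\ell(y_0)$ near $y_0$. The new field is fibered, the orbit $\{y=y_0\}$ is unchanged, and all nearby orbits have the same period. Flowing a short transversal gives the embedding $j$.

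\begin{lemma}\label{lem:excursion}
Let $\chi(M)<0$, let $(\phi,\Phi)\in\cF$, let $U\subset M$ be non-empty and open, and let $\gamma>0$. Then there is $(\tilde\phi,\tilde\Phi)\in\cF$ such that
\begin{enumerate}
\item $\dist(\tilde\phi^t(x),\phi^t(x))<\gamma$ for all $x\in M$ and $|t|\leq 1/\gamma$,
\item $\tilde\Phi(\R)$ meets $U$, and
\item $\dist(\tilde\Phi(t),\Phi(\R))<\gamma$ during more than a proportion $1-\gamma$ of the period of $\tilde\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Homeomorphisms of $M$ are uniformly continuous, so we may assume that $\phi=\phi_V$, $V=v\,\partial_x$, and $\Phi(\R)=\{y=0\}$. Choose a closed band $A=\{|y|\leq y_1\}$ which misses $o$, does not contain $U$, and lies at distance less than $\gamma$ from $\Phi(\R)$. Let $\beta\geq 0$ be a smooth function on $\R/\Z$ with integral $1$, supported in $(-y_1,y_1)$. For $m,k\in\N$ put
$$V_{m,k}=v\Big(\partial_x+\frac{1}{m+k\beta(y)}\,\partial_y\Big),\qquad z=x-\int_{1/2}^y(m+k\beta(t))\,dt \pmod 1.$$
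Then $(y,z)$ are coordinates on the torus in which $V_{m,k}$ is a positive multiple of $\partial_y$, so $V_{m,k}$ is fibered. As $m\to\infty$ it converges to $V$, uniformly in $k$. Fix $m$ so that its flow satisfies (1) for all $k$.

Outside $A$, neither $z$ nor $V_{m,k}$ depends on $k$. Choose a point of $\T^2\setminus\{o\}$ which lies in $U\setminus A$ and at which $z\neq z(o)$. Its orbit is periodic. During one period it spends a time independent of $k$ outside $A$, and time at least $k/\max(\psi v)$ in $A$. Take $k$ large and mark this orbit as described above.
\end{proof}

\section{Templates and their set-valued generators}\label{sec:templates}

\begin{definition}
A {\em template} $\cS$ consists of
\begin{itemize}
\item a marked flow $(\phi,\Phi)\in\cF$, whose period we denote by $\ell$,
\item a box $Q=\prod_{i=1}^d\{0,\ldots,q_i-1\}$, where the $q_i$ are distinct odd primes,
\item a vector $\alpha\in\R^d$ with $\alpha_i=\ell k_i/q_i$, where $k_i\in\Z$ and $q_i\nmid k_i$,
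\item an interval $J=[0,\sigma]$ with $0<\sigma<\ell/|Q|$, and
\item a non-empty finite set $W$ of {\em names}, with a map $s\colon W\to J$.
\end{itemize}
\end{definition}

The action of the template is $\rho^a=\phi^{\alpha\cdot a}$. For $b\in Q$ and $a\in\Z^d$, let $b\oplus a$ be the element of $Q$ congruent to $b+a$ modulo $\prod_i q_i\Z$. By the Chinese remainder theorem, the numbers $\alpha\cdot b$, $b\in Q$, represent each multiple of $\ell/|Q|$ modulo $\ell$ exactly once. So the {\em cells}
$$I_b=\Phi(J+\alpha\cdot b),\qquad b\in Q,$$
are disjoint arcs, and $\rho^a(I_b)=I_{b\oplus a}$. We put $Z=Q\times W$ and define
$$p\colon Z\to M,\qquad p(b,w)=\Phi(s(w)+\alpha\cdot b).$$
Then $\rho^a(p(b,w))=p(b\oplus a,w)$. The template is {\em injective} if $s$, and hence $p$, is injective. The {\em set-valued generators} are the closed relations
$$R_i=\Gamma(\rho^{e_i})\ \cup\bigcup_{b\in Q,\ b+e_i\notin Q}I_b\times I_{b\oplus e_i},\qquad i=1,\ldots,d.$$
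Thus a point follows $\rho$, except that it may jump within its cell when $b$ crosses the boundary of $Q$. Let $\mesh(\cS)$ be the largest diameter of a cell $I_b$ with $b\in\partial Q$. Every horizontal or vertical section of $R_i$ has diameter at most $\mesh(\cS)$. The other cells will typically be large.

A word $\omega(a)=(b_a,w_a)\in Z$, indexed by a box $B$, is {\em coherent} if, whenever $a,a+e_i\in B$,
$$b_{a+e_i}=b_a\oplus e_i,\qquad\text{and}\qquad w_{a+e_i}=w_a\ \text{ if }\ b_a+e_i\in Q.$$
In other words, $\omega$ is a piece of a periodic tiling of $\Z^d$ by translates of $Q$, in which each tile carries an arbitrary name.

Two templates are {\em equivalent} if they have the same $Q$, $W$, $\rho$, $p$, and the same cells. If $\chi(M)\geq 0$, then $\ell=1$, and $\rho(\Z^d)$ is the finite group generated by $\phi^{1/|Q|}$. This leaves a lot of freedom in the choice of the flow. The following lemma adapts an argument from \cite{FH}.

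\begin{lemma}\label{lem:adjust}
Let $\chi(M)\geq 0$, let $\cS$ be a template, and let $U\subset M$ be non-empty and open. Then $\cS$ is equivalent to a template whose marked orbit meets $U$. If $\chi(M)=0$, $O$ is a non-empty $\rho$-invariant open set, and $\delta>0$, then we can also arrange that every orbit of the flow spends at least a proportion $1-\delta$ of its period in $O$.
\end{lemma}
\begin{proof}
Write $q=|Q|$. Since $q$ is odd, the group $\rho(\Z^d)$ acts freely outside the fixed points of the flow, of which there are at most two. Remove these points and the cells from $M$, and let $M^*$ be the quotient of the rest by $\rho$. It is a connected surface. So finitely many disjoint closed discs in $M^*$ can be moved into any prescribed non-empty open sets by a compactly supported isotopy. Lifting the isotopy gives a homeomorphism of $M$ which commutes with $\rho$ and is the identity on the cells. Conjugating the marked flow by it gives an equivalent template. The marked orbit is $\rho$-invariant, so for the first claim it suffices to move a small disc meeting its image in $M^*$ into the image of $U$.

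Now let $\chi(M)=0$. We first note that $J$ can be replaced by an arbitrarily short interval $J_1=[0,\sigma_1]$. Take an increasing homeomorphism $g$ of $\R$ which commutes with the translation by $1/q$ and maps $J_1$ onto $J$. The homeomorphism
$$j(u,y)\mapsto j\big((1-|y|)g(u)+|y|u,\,y\big),$$
extended by the identity, commutes with $\rho$. Conjugating by it, and replacing $J$ and $s$ by $J_1$ and $g^{-1}\circ s$, gives an equivalent template. So we may assume that $2q\sigma<\min\{1,\delta\}/4$.

Use coordinates in which the flow is standard. The lifts of the cells to $\R^2$ lie in the strips $x\in x_0+J+\frac1{2q}\Z$, for some $x_0$. For a large multiple $m$ of $2q$, the lines $x\pm y\in\frac1m\Z$ cut the plane into squares. These are freely permuted by the group generated by the deck transformations and the horizontal translation by $1/q$. Discard the closed squares which meet a lift of a cell. They occupy a proportion at most $2q(\sigma+2/m)<\delta/2$ of every horizontal line. Shrink the other squares slightly about their centers, all by the same factor, so that they still occupy a proportion at least $1-\delta$ of every horizontal line. They project to finitely many disjoint discs in $M^*$.

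Add one more small disc, disjoint from these, around a point where the marked orbit crosses one of the lines outside the cells. Move this disc into the image of $U$, and all the others into the image of $O$.
\end{proof}

For a template with $\chi(M)=0$ and a continuous $f\colon M\to\R$, we write
$$f_\cS(x)=\frac1{|Q|}\sum_{b\in Q}f(\rho^bx)$$
for the average of $f$ over the $\rho$-orbit of $x$.

\begin{lemma}\label{lem:robust}
Let $\chi(M)=0$, and assume that $f_\cS(M)$ lies in an open interval $C$. Then there is $\eps>0$ with the following property. If $\hat\rho$ is an action with $\Gamma(\hat\rho^{e_i})\subset N_\eps(R_i)$ for all $i$, then $\int f\,d\mu\in C$ for every $\hat\rho$-invariant probability measure $\mu$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of $(x_a)\in M^{\Z^d}$ such that $(x_a,x_{a+e_i})\in R_i$ for all $a$ and $i$. Take $(x_a)\in\Omega$. If no $x_a$ lies in a cell, then $x_a=\rho^ax_0$ for all $a$. Otherwise there is $b\in Q$ such that $x_a\in I_{b\oplus a}$ for all $a$. In both cases $\Z^d$ is tiled by translates of $Q$, on each of which $(x_a)$ is a piece of a $\rho$-orbit. So the averages of $f(x_a)$ over large cubes approach the compact interval $f_\cS(M)$, uniformly on $\Omega$. Hence the integral of $f(x_0)$ lies in $C$ for every shift-invariant probability measure on $\Omega$.

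Suppose the lemma fails for a sequence $\eps\to 0$. Push the corresponding measures to $M^{\Z^d}$ by the maps $x\mapsto(\hat\rho^ax)_a$, and take a weak limit point. It is a shift-invariant measure on $\Omega$ for which the integral of $f(x_0)$ lies outside $C$, a contradiction.
\end{proof}

\section{Refining a template}\label{sec:step}

We now turn coherent words of one template into pieces of true orbits of the next one. Objects belonging to a template $\cS'$ are denoted with primes.

\begin{proposition}\label{prop:step}
Let $\cS$ be a template, let $U\subset M$ be non-empty and open, and let $0<\delta<1$. Then there is $L\in\N$ such that, for all sufficiently large distinct primes $q_1',\ldots,q_d'$, there are an injective template $\cS'$ with
$$Q'=\prod_{i=1}^d\{0,\ldots,q_i'-1\},\qquad W'=(Z\times\{0,1\})^{Q'},$$
and a set $G\subset Q'$ with $|G|\geq(1-\delta)|Q'|$, which satisfy the following.
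\begin{itemize}
\item[(a)] $R_i'\subset N_\delta(R_i)$ for all $i$, and $\mesh(\cS')<\delta$.
\item[(b)] Let $b\in G$, let $\bw\in W'$, and let $\omega\colon Q'\to Z$ be the first component of $\bw$. If $\omega$ is coherent on $Q'\cap(b+[-L,L]^d)$, then
$$\dist(p'(b,\bw),p(\omega(b)))<\delta.$$
\item[(c)] There is $b^*\in Q'$ such that $p'(b^*,\bw)\in U$ for all $\bw\in W'$.
\end{itemize}
\end{proposition}
\begin{proof}
If $\chi(M)\geq 0$, then by Lemma~\ref{lem:adjust} we may assume that $\Phi(\R)$ meets $U$.

\smallskip
{\em Step 1: constants.} Fix $0<\eta\leq\delta/3$ and an integer $K\geq 4/\delta$, and put $H=2K\ell$. (The number $K$ will matter only in Proposition~\ref{prop:averages}.) Choose $\kappa>0$ such that $\dist(\Phi(t),\Phi(t'))<\eta$ whenever $|t-t'|\leq\kappa$.

For a cube $B\subset\Z^d$ of side $L$ and $a\in B$, let $\Delta_B(a)$ be the distance from $a$ to $\partial B$. The {\em core} of $B$ is the set where $\kappa\Delta_B\geq H$. Choose $L$ so large that the core occupies a proportion at least $1-\delta/2$ of $B$, and so does the union of the tiles contained in $B$, for any tiling of $\Z^d$ by translates of $Q$.

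By uniform continuity there is $0<\gamma<\delta/4$ with the following property. If a flow $\tilde\phi$ satisfies Lemma~\ref{lem:excursion}(1), $|\alpha'-\alpha|<\gamma$, and $\dist(x,x')<\gamma$, then
\begin{equation}\label{eq:close}
\dist\big(\tilde\phi^{\alpha'\cdot a+v}(x'),\phi^{\alpha\cdot a+v}(x)\big)<\eta\quad\text{for }|a|\leq L,\ 0\leq v\leq H.
\end{equation}

\smallskip
{\em Step 2: active cubes.} Take $(\tilde\phi,\tilde\Phi)\in\cF$ satisfying (1)--(3) of Lemma~\ref{lem:excursion}, and let $\ell'$ be its period. If $\chi(M)\geq 0$, we simply take $(\tilde\phi,\tilde\Phi)=(\phi,\Phi)$. For large primes $q_i'$, choose $\alpha_i'=\ell'k_i'/q_i'$ with $q_i'\nmid k_i'$ and $|\alpha'-\alpha|<\gamma$. By \eqref{eq:close},
\begin{equation}\label{eq:graph}
\Gamma(\tilde\phi^{\alpha_i'})\subset N_\eta(R_i).
\end{equation}
The numbers $\alpha'\cdot a$, $a\in Q'$, are equally spaced modulo $\ell'$. So, if the primes are large, there is $b^*\in Q'$ with $\tilde\Phi(\alpha'\cdot b^*)\in U$, and a proportion at least $1-\gamma$ of all $a\in Q'$ satisfy
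\begin{equation}\label{eq:near}
\dist(\tilde\Phi(\alpha'\cdot a),\Phi(\R))<\gamma.
\end{equation}

Partition $\Z^d$ into the cubes $Ln+\{0,\ldots,L-1\}^d$, $n\in\Z^d$. The {\em class} of such a cube, and of each of its points, is the residue $k\in\{0,\ldots,K-1\}$ of $n_1$ modulo $K$. A cube is {\em active} if it lies in $Q'$, does not contain $b^*$, and contains a point satisfying \eqref{eq:near}. Let $G$ be the union of the cores of the active cubes. For large primes the active cubes cover a proportion at least $1-\delta/2$ of $Q'$, so $|G|\geq(1-\delta)|Q'|$. By \eqref{eq:close} and \eqref{eq:near}, for every active cube $B$ there is $t_B\in\R$ such that
\begin{equation}\label{eq:shadow}
\dist\big(\tilde\Phi(\alpha'\cdot a+v),\Phi(t_B+\alpha\cdot a+v)\big)<\eta\quad\text{for }a\in B,\ 0\leq v\leq H.
\end{equation}

\smallskip
{\em Step 3: patterns.} Given $\bw\in W'$, we define $c_\bw\colon Q'\to[0,H]$. It is $0$ outside the active cubes. Let $B$ be an active cube of class $k$. If the first component of $\bw$ is coherent on $B$, denote its restriction to $B$ by $(b_a,w_a)_{a\in B}$. Otherwise let $(b_a,w_a)_{a\in B}$ be any coherent word. By coherence, $\alpha\cdot b_a-\alpha\cdot a$ is constant modulo $\ell$ on $B$. Hence there is $x_B\in[2k\ell,(2k+1)\ell)$ such that
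\begin{equation}\label{eq:phase}
t_B+\alpha\cdot a+x_B\equiv\alpha\cdot b_a\pmod\ell\quad\text{for all }a\in B.
\end{equation}
We put
$$c_\bw(a)=\min\{x_B+s(w_a),\ \kappa\Delta_B(a)\},\qquad a\in B.$$
On the core of $B$ we have $c_\bw(a)=x_B+s(w_a)\in[2k\ell,(2k+2)\ell]$, so \eqref{eq:shadow} and \eqref{eq:phase} give
\begin{equation}\label{eq:core}
\dist\big(\tilde\Phi(\alpha'\cdot a+c_\bw(a)),p(b_a,w_a)\big)<\eta\quad\text{for $a$ in the core of $B$.}
\end{equation}
The function $c_\bw$ vanishes at $b^*$ and on the boundary of every active cube, and therefore on $\partial Q'$. Extend it to $\Z^d$ periodically with respect to $\prod_i q_i'\Z$.

We claim that if $c_\bw(a)\neq c_\bw(a+e_i)$ and $v,v'\in\langle c_\bw(a),c_\bw(a+e_i)\rangle$, then
\begin{equation}\label{eq:claim}
\big(\tilde\Phi(\alpha'\cdot a+v),\ \tilde\Phi(\alpha'\cdot(a+e_i)+v')\big)\in N_{2\eta}(R_i).
\end{equation}
One of the two values of $c_\bw$ is non-zero, so by periodicity we may assume that $a$ and $a+e_i$ lie in the same active cube $B$. By \eqref{eq:shadow}, it suffices to show that the pair
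$$\big(\Phi(t_B+\alpha\cdot a+v),\ \Phi(t_B+\alpha\cdot(a+e_i)+v')\big)$$
lies in $N_\eta(R_i)$. By Lemma~\ref{lem:min}(iii) there are two cases. In the first, $|v-v'|\leq\kappa$, and the pair is within $\eta$ of $\Gamma(\rho^{e_i})$. In the second, $v$ and $v'$ lie in the non-degenerate interval $x_B+\langle s(w_a),s(w_{a+e_i})\rangle\subset x_B+J$. Then $w_a\neq w_{a+e_i}$, so coherence gives $b_a+e_i\notin Q$. By \eqref{eq:phase}, the pair lies in $I_{b_a}\times I_{b_a\oplus e_i}\subset R_i$. This proves \eqref{eq:claim}.

\smallskip
{\em Step 4: folding.} Choose $0<\eps\leq\eta/4$ such that the $2\eps$-ball about $\tilde\Phi(\alpha'\cdot b^*)$ lies in $U$. Choose $J'=[0,\sigma']$ with $0<\sigma'<\ell'/|Q'|$ so short that $\dist(\tilde\Phi(t),\tilde\Phi(t+u))<\eps$ for all $t\in\R$ and $u\in J'$. Divide $J'$ into equal intervals $J_\bw$, $\bw\in W'$, and let $s'(\bw)$ be the midpoint of $J_\bw$. Let $\lambda\colon J'\to[0,H]$ be continuous, equal to $0$ at the endpoints of these intervals and to $H$ at their midpoints. Define a continuous $\ell'$-periodic function $c$ by
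$$c(u+\alpha'\cdot a)=\min\{c_\bw(a),\lambda(u)\}\quad\text{for }u\in J_\bw,\ a\in\Z^d,$$
and $c=0$ outside $J'+(\ell'/|Q'|)\Z$. Apply Lemma~\ref{lem:fold} to $(\tilde\phi,\tilde\Phi)$, $c$, and $\eps$. The resulting marked flow $(\phi',\Phi')$, with $Q'$, $\alpha'$, $J'$, $W'$, and $s'$, is the injective template $\cS'$.

\smallskip
{\em Step 5: verification.} Lemma~\ref{lem:fold}(i) gives
$$\dist\big(p'(b,\bw),\tilde\Phi(\alpha'\cdot b+c_\bw(b))\big)<2\eps.$$
This implies (c), and together with \eqref{eq:core} it implies (b). In the same way, for $b\in\partial Q'$ the cell $I_b'$ lies within $2\eps$ of $\tilde\Phi(\alpha'\cdot b)$. Thus $\mesh(\cS')\leq 4\eps<\delta$, and by \eqref{eq:graph} the products of cells in $R_i'$ lie in $N_\delta(R_i)$.

It remains to consider the graphs of the maps $\rho'^{e_i}$. Call a family of the form $(\tilde\phi^{\alpha'\cdot a}(x'))_{a\in\Z^d}$ {\em straight}. Every $\rho'$-orbit contains a point $x$ such that $(\rho'^ax)_{a\in\Z^d}$ stays within $2\eps$ either of a straight family, or of a family
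\begin{equation}\label{eq:orbits}
\big(\tilde\Phi(\alpha'\cdot a+r_P(c_\bw(a)))\big)_{a\in\Z^d}
\end{equation}
for some $\bw\in W'$ and some compact interval $P$. To see this, apply Lemma~\ref{lem:fold}(ii). Its first alternative gives a straight family. So does the second if $u\notin J'+(\ell'/|Q'|)\Z$, since then $c(u+\alpha'\cdot a)=0$ for all $a$. Otherwise, after moving along the orbit, we may assume that $u\in J_\bw$. Then $c(u+\alpha'\cdot a)=r_{[0,\lambda(u)]}(c_\bw(a))$, and Lemma~\ref{lem:min}(i) leads to \eqref{eq:orbits}.

Consider the terms with indices $a$ and $a+e_i$ in such a family. If the family is straight, or if the two values of $r_P\circ c_\bw$ agree, then they form a point of $\Gamma(\tilde\phi^{\alpha_i'})$. Otherwise they form a point of $N_{2\eta}(R_i)$, by Lemma~\ref{lem:min}(ii) and \eqref{eq:claim}. Since $2\eta+2\eps<\delta$, this and \eqref{eq:graph} complete the proof of (a).
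\end{proof}

For unique ergodicity we must control the averages along all orbits of $\rho'$, including the truncated patterns \eqref{eq:orbits}. That is why the cubes of different classes were placed at different heights: a truncation can cut through at most two classes.

\begin{proposition}\label{prop:averages}
In Proposition~\ref{prop:step}, assume that $\chi(M)=0$. Let $f\colon M\to[-1,1]$ be continuous, and let $C$ be an open interval containing $f_\cS(p(Z))$. Then $L$ and, for all sufficiently large primes, $\cS'$ can be chosen so that in addition $f_{\cS'}(M)\subset C$.
\end{proposition}
\begin{proof}
Let $C_0$ be the convex hull of the finite set $f_\cS(p(Z))$. Decreasing $\delta$, we may assume that $N_{10\delta}(C_0)\subset C$. Let $O$ be the set where $f_\cS$ is at distance less than $\delta$ from $C_0$. We run the previous proof, starting with a template given by the second part of Lemma~\ref{lem:adjust}. We take $\eta$ so small that $|f(x)-f(x')|<\delta$ whenever $\dist(x,x')<3\eta$. Recall that now $\tilde\phi=\phi$ and $\ell=\ell'=1$.

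The functions $f$ and $f_\cS$ have the same mean over any orbit of $\phi$, and this mean is within $3\delta$ of $C_0$. Let $Q_k'$ be the set of points of $Q'$ of class $k$. For large primes, $|Q_k'|\leq 2|Q'|/K$. Since $d\geq 2$, the set $Q_k'$ is a union of full rows of $Q'$ in the direction $e_d$. Along each such row, $\alpha'\cdot a$ runs through $q_d'$ equally spaced points modulo $1$. So, for large primes, the average of $f$ over $Q_k'$ along any straight family is within $4\delta$ of $C_0$. In particular, the same holds for the average over $Q'$.

Now take a $\rho'$-orbit. If it stays within $2\eps$ of a straight family, then its average is within $5\delta$ of $C_0$. Otherwise $(\rho'^ax)$ stays within $2\eps$ of a family \eqref{eq:orbits}. We define $F\colon Q'\to[-1,1]$ on each $Q_k'$ according to the behavior of $r_P$ on the interval $[2k,2k+2]$, which contains $c_\bw(G\cap Q_k')$.
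\begin{itemize}
\item If $r_P$ has a constant value $v$ there, let $F(a)=f(\Phi(\alpha'\cdot a+v))$.
\item If $r_P$ is the identity there, let $F(a)=f(p(b_a,w_a))$ on the active cubes, with the words from Step~3. Elsewhere in $Q_k'$, let $F$ take a value in $C_0$.
\item Otherwise, let $F$ take a value in $C_0$. This happens for at most two $k$, because $(2k,2k+2)$ must contain an endpoint of $P$.
\end{itemize}
The average of $f\circ p$ over a complete tile of a coherent word lies in $C_0$. So in the second case, by the choice of $L$, the average of $F$ over each active cube is within $\delta$ of $C_0$. Altogether, the average of $F$ over $Q'$ is within $4\delta$ of $C_0$.

For $a\in G$ outside the two exceptional classes we have $|F(a)-f(\rho'^ax)|<\delta$, where in the second case we use \eqref{eq:core}. The remaining points form a proportion at most $\delta+4/K\leq 2\delta$ of $Q'$. Hence $f_{\cS'}(x)$ is within $4\delta+\delta+4\delta$ of $C_0$, and so it lies in $C$.
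\end{proof}

\section{Models on surfaces}\label{sec:main}

Both theorems follow from the same construction. Fix a dense sequence $(x_n)$ in $M$, and let $U_n$ be the open ball of radius $2^{-n}$ about $x_n$. We construct injective templates $\cS_n$, $n\geq 1$, whose objects carry the index $n$. We start from any template $\cS_1$ with a single name.

Given $\cS_n$ and a map $\zeta_n\colon W_n\to W_n$, let $\cS_n^\circ$ be the template obtained by replacing $s_n$ with $s_n\circ\zeta_n$. It has the same action and set-valued generators as $\cS_n$, and $p_n^\circ(b,w)=p_n(b,\zeta_n(w))$. Choose $\delta_n>0$ so small that
\begin{itemize}
\item[(D1)] $\delta_n<1/(16|Q_n|)$, and distinct points of $p_n(Z_n)$ are more than $4\delta_n$ apart;
\item[(D2)] if $n\geq 2$, then $\delta_n\leq\delta_{n-1}/2$, and all horizontal and vertical sections of the sets $N_{2\delta_n}(R_{n,i})$ have diameter less than $\delta_{n-1}$.
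\end{itemize}
Let $\cS_{n+1}$, $L_n$, and $G_n\subset Q_{n+1}$ be given by Proposition~\ref{prop:step} for $\cS_n^\circ$, $U_n$, and $\delta_n$, with all primes greater than $2^{n+1}$. Since $\mesh(\cS_{n+1})<\delta_n$, compactness shows that (D2) can be satisfied at the next step. Note that $\delta_n<2^{-n}$ and $\sum_{m\geq n}\delta_m\leq 2\delta_n$.

\begin{lemma}\label{lem:limit}
The generators $\rho_n^{e_i}$ converge uniformly to the generators of an action $\rho$, and $\Gamma(\rho^{e_i})\subset N_{2\delta_n}(R_{n,i})$ for all $n$ and $i$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:step}(a), $\Gamma(\rho_m^{e_i})\subset R_{m,i}\subset N_{2\delta_n}(R_{n,i})$ for all $m\geq n$. By (D2), the sequences $(\rho_m^{e_i})_m$ and $(\rho_m^{-e_i})_m$ are uniformly Cauchy. Their limits are mutually inverse homeomorphisms, and commutativity passes to the limit.
\end{proof}

We next code a free system $(Y,\nu,T)$. Fix Borel sets $Y_1,Y_2,\ldots$ which separate the points of $Y$. For a Borel map $b_n\colon Y\to Q_n$, let $D_n$ be the set of $y$ such that $b_n(T^ay)\neq b_n(y)\oplus a$ for some $|a|\leq L_n$. We choose $b_n$ so that
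\begin{equation}\label{eq:towers}
\nu(D_n)<\delta_n\quad\text{and}\quad\nu(b_n^{-1}(b))\geq\frac{1-\delta_n}{|Q_n|}\ \text{ for all }b\in Q_n.
\end{equation}
To do this, apply Theorem~\ref{thm:rokhlin}, with $\eps=\delta_n/2$, to a cube $B$ whose side is a large multiple of $|Q_n|$. Put $b_n=0\oplus a$ on $T^aE$ for $a\in B$, and $b_n=0$ elsewhere.

We define $\xi_n=(b_n,w_n)\colon Y\to Z_n$ inductively. The map $w_1$ is constant. For $y\in Y$ and $b\in Q_{n+1}$, let $\bw^{y,b}\in W_{n+1}$ be the name
$$\bw^{y,b}(a)=\big(\xi_n(T^{a-b}y),\ 1_{Y_n}(T^{a-b}y)\big),\qquad a\in Q_{n+1},$$
and put $w_{n+1}(y)=\bw^{y,b_{n+1}(y)}$. Evaluating at $a=b_{n+1}(y)$, we see that $\xi_{n+1}(y)$ determines $\xi_n(y)$ and $1_{Y_n}(y)$. Finally, let
$$\pi_n=p_n\circ\xi_n,\qquad\pi_n^\circ=p_n^\circ\circ\xi_n.$$

The name $w_n(y)$ depends only on the point $T^{-b_n(y)}y$. So, for $y\notin D_n$, the word $a\mapsto\xi_n(T^ay)$ is coherent on $[-L_n,L_n]^d$. Proposition~\ref{prop:step}(b) now gives
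\begin{equation}\label{eq:coding}
\dist\big(p_{n+1}(a,\bw^{y,b}),\pi_n^\circ(T^{a-b}y)\big)<\delta_n\quad\text{if }a\in G_n,\ T^{a-b}y\notin D_n.
\end{equation}

\begin{proposition}\label{prop:model}
If $\nu(\{\pi_{n+1}^\circ\neq\pi_{n+1}\})\leq\delta_n$ for all $n$, then $\rho$ models $(Y,\nu,T)$.
\end{proposition}
\begin{proof}
Let $A_n=D_n\cup\{b_{n+1}\notin G_n\}\cup\{\pi_{n+1}^\circ\neq\pi_{n+1}\}$. By \eqref{eq:towers}, the second set has measure at most $\delta_n+\delta_{n+1}$, so $\nu(A_n)\leq 4\delta_n$. Taking $a=b=b_{n+1}(y)$ in \eqref{eq:coding}, we get $\dist(\pi_{n+1}^\circ,\pi_n^\circ)<\delta_n$ outside $A_n$. The set $Y^*$ of points which lie in only finitely many $A_n$ has full measure. On it, $\pi_n^\circ=\pi_n$ eventually, and these maps converge to a Borel map $\pi$. Moreover,
\begin{equation}\label{eq:tail}
\dist(\pi,\pi_n^\circ)\leq 2\delta_n\ \text{ outside }\bigcup_{m\geq n}A_m,\qquad\nu\Big(\bigcup_{m\geq n}A_m\Big)\leq 8\delta_n.
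\end{equation}

The map $\pi$ is injective on $Y^*$. Indeed, if $\pi(y)=\pi(y')$, then $\dist(\pi_n(y),\pi_n(y'))\leq 4\delta_n$ for all large $n$. By (D1), $\xi_n(y)=\xi_n(y')$ for all large $n$, and hence for all $n$. So $y$ and $y'$ lie in the same sets $Y_n$, and $y=y'$.

If $y\notin D_n$ and $b_n(y)+e_i\in Q_n$, then $\pi_n(T^{e_i}y)=\rho_n^{e_i}(\pi_n(y))$ by coherence. By \eqref{eq:towers}, these conditions fail on a set of measure at most $2\delta_n+2^{-n}$. So for almost every $y$ they hold for all large $n$, and Lemma~\ref{lem:limit} gives $\pi\circ T^{e_i}=\rho^{e_i}\circ\pi$ almost everywhere. An injective Borel map between standard Borel spaces is a Borel isomorphism onto its image. Thus $\pi$ is an isomorphism between $(Y,\nu,T)$ and $(M,\pi_*\nu,\rho)$.

Finally, let $n\geq 2$. By Proposition~\ref{prop:step}(c), \eqref{eq:towers}, and (D1), we have $\pi_n^\circ\in U_{n-1}$ on a set of measure at least $1/(2|Q_n|)>8\delta_n$. By \eqref{eq:tail}, the support of $\pi_*\nu$ comes within $2^{1-n}+2\delta_n$ of $x_{n-1}$. Every tail of $(x_n)$ is dense, so the support is $M$.
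\end{proof}

\begin{theorem}\label{thm:universal}
Every closed connected surface admits a $\Z^d$-action which models every free system.
\end{theorem}
\begin{proof}
Let every $\zeta_n$ be the identity. Then the templates and the action $\rho$ are constructed without reference to any system, and $\pi_n^\circ=\pi_n$. Proposition~\ref{prop:model} applies to every free system.
\end{proof}

\begin{theorem}\label{thm:strict}
Let $M$ be the torus or the Klein bottle. Then every free ergodic system is modeled by a minimal and uniquely ergodic $\Z^d$-action on $M$.
\end{theorem}
\begin{proof}
Let $f_1,f_2,\ldots$ list a countable dense set of continuous functions $M\to[-1,1]$, each of them infinitely often. We construct the templates and the coding simultaneously, together with open intervals $C_n$ such that
\begin{equation}\label{eq:names}
(f_n)_{\cS_n}(p_n^\circ(Z_n))\subset C_n\quad\text{and}\quad(f_n)_{\cS_{n+1}}(M)\subset C_n.
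\end{equation}
Start with $C_1=(-2,2)$. Suppose that $\cS_n$, $\zeta_n$, and $C_n$ satisfy the first inclusion, and that $\xi_m$ is defined for $m<n$. Choose $\delta_n$ satisfying (D1) and (D2), and so small that $|f_{n+1}(x)-f_{n+1}(x')|<2^{-n}$ whenever $\dist(x,x')<\delta_n$. If $n\geq 2$, we also require that $2\delta_n$ is at most the number $\eps$ given by Lemma~\ref{lem:robust} for $\cS_n$, $f_{n-1}$, and $C_{n-1}$.

Proposition~\ref{prop:averages}, applied to $\cS_n^\circ$, $f_n$, and $C_n$, gives $L_n$. Now choose $b_n$ as in \eqref{eq:towers}. This determines $\xi_n$ and $\pi_n^\circ$. Put
$$m_n=\int f_{n+1}\circ\pi_n^\circ\,d\nu,\qquad C_{n+1}=(m_n-2^{3-n},\,m_n+2^{3-n}).$$
Only now do we choose the sides of $Q_{n+1}$. By Lemma~\ref{lem:ergodic}, we can take them so large that the following holds for all $y$ in a set $E_n$ of measure at least $1-\delta_n$, and all $b\in Q_{n+1}$. Among the points $T^{a-b}y$, $a\in Q_{n+1}$, a proportion less than $2\delta_n$ lies in $D_n$, and the average of $f_{n+1}\circ\pi_n^\circ$ over these points is within $\delta_n$ of $m_n$. Proposition~\ref{prop:averages} then gives $\cS_{n+1}$ satisfying the second inclusion in \eqref{eq:names}.

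Call $\bw\in W_{n+1}$ {\em typical} if the average of $f_{n+1}$ over the orbit $p_{n+1}(Q_{n+1}\times\{\bw\})$ lies in $C_{n+1}$. Let $y\in E_n$ and $b\in Q_{n+1}$. The inequality in \eqref{eq:coding} holds for all $a$ outside a proportion $3\delta_n$ of $Q_{n+1}$. So the average for $\bw^{y,b}$ is within $\delta_n+2^{-n}+6\delta_n<2^{3-n}$ of $m_n$, and $\bw^{y,b}$ is typical. Let $\zeta_{n+1}$ be a retraction of $W_{n+1}$ onto the set of typical names. Then the first inclusion in \eqref{eq:names} holds for $n+1$. Moreover, $\pi_{n+1}^\circ=\pi_{n+1}$ on $E_n$, however $b_{n+1}$ is chosen later. This completes the induction.

By Proposition~\ref{prop:model}, the limit action $\rho$ models the system. By Lemmas~\ref{lem:limit} and \ref{lem:robust}, $\int f_n\,d\mu\in C_n$ for every $n$ and every $\rho$-invariant probability measure $\mu$. The lengths of the intervals $C_n$ tend to $0$, so all these measures agree on a dense set of functions. Thus $\rho$ is uniquely ergodic. Every non-empty closed invariant set carries an invariant measure, and the only invariant measure has full support, so $\rho$ is minimal.
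\end{proof}

\begin{corollary}\label{cor:area}
Let $M$ be a closed connected Riemannian surface of area $1$. Every free system is isomorphic to a $\Z^d$-action by area-preserving homeomorphisms of $M$. If the system is ergodic and $\chi(M)=0$, then the action can be chosen minimal and uniquely ergodic.
\end{corollary}
\begin{proof}
The measure of a free system has no atoms. Conjugate the action from Theorem~\ref{thm:universal} or Theorem~\ref{thm:strict} by the homeomorphism from Theorem~\ref{thm:OU}.
\end{proof}

\begin{corollary}
For every $h\in[0,\infty]$ there is a minimal and uniquely ergodic $\Z^d$-action on the two-torus with topological entropy $h$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:strict} to a Bernoulli shift of entropy $h$ if $h>0$, and to a free action by circle rotations if $h=0$. By the variational principle \cite{Mis}, the topological entropy equals the entropy of the only invariant measure.
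\end{proof}

\begin{remark}\label{rem:sharp}
Theorem~\ref{thm:strict} fails if $\chi(M)\neq 0$. In that case every homeomorphism of $M$ has a periodic point \cite{Ful}. So for some $k\geq 1$ the fixed point set of $\rho^{ke_1}$ is non-empty, closed, and invariant. If $\rho$ is minimal, then $\rho^{ke_1}$ is the identity, and $\rho$ models no free system.

The dimension in Corollary~\ref{cor:area} cannot be lowered, since length-preserving homeomorphisms of the circle are isometries. Nor can the homeomorphisms be Lipschitz in general. If they were, the number of $\eps$-separated orbits over a cube of side $n$ would be at most exponential in $n$, and the entropy of the action would be zero.
\end{remark}

\end{document}
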